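\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Hol}{Hol}

\begin{document}

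\title[Brane quantization and the Riemann--Hilbert correspondence]{Brane quantization and the Riemann--Hilbert correspondence for quantum tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The endomorphism algebra of the space-filling coisotropic A-brane on $(\C^\times)^{2n}$ is a quantum torus, and brane quantization predicts that its holonomic modules are classified by Lagrangian A-branes. We prove the mirror form of this prediction for every $n$ and every $q$ with $|q|\neq1$. Holonomic modules with a given characteristic cone are equivalent to vector bundles on the abelian variety $(\C^\times/q^{\Z})^n$ that carry a piecewise quadratic Stokes filtration with semi-homogeneous graded pieces. This is a Riemann--Hilbert correspondence for irregular $q$-difference systems in several variables, of the kind proposed by Kontsevich and Soibelman. It implies that these categories of modules are invariant under modular transformations of $q$.
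\end{abstract}

\maketitle

\section{Introduction}

A holomorphic symplectic form $\Omega$ on a manifold $X$ is the datum underlying a space-filling coisotropic A-brane $\cB_{cc}$ in the sense of Kapustin--Orlov \cite{KO}. According to Gukov--Witten \cite{GW}, the algebra $\Hom_A(\cB_{cc},\cB_{cc})$ is a non-formal quantization of the regular functions on $X$, and each Lagrangian A-brane $\cB$ yields a module over it:
\begin{equation}\label{eq:GW}
\cB\longmapsto\Hom_A(\cB,\cB_{cc}).
\end{equation}
In the strongest form of this proposal, \eqref{eq:GW} identifies Lagrangian A-branes with holonomic modules. This expectation goes back to Kapustin \cite{Kap}, and it is the subject of the generalized Riemann--Hilbert correspondence of Kontsevich--Soibelman \cite{KS}.

Recent work approaches \eqref{eq:GW} through SYZ mirror symmetry. Chan--Leung--Li--Suen--Yau \cite{CLLSY} treat semi-flat fibrations, and Suen--Yau treat resolutions of type $A$ singularities \cite{SY1} and cluster varieties \cite{SY2}. In each case the algebra is glued from quantum tori and is identified with the endomorphism algebra of a mirror B-brane. The level $k$ is an integer, so the parameter $q$, which is $e^{-\pi\sqrt{-1}/k}$ in \cite{SY1}, is a root of unity. Modules are constructed for particular branes, namely torus fibers and positive loci.

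In this article, we describe \emph{all} holonomic modules in mirror terms when $X=(\C^\times)^{2n}$ and the level is any non-real number, so that $|q|\neq1$. The algebra is the quantum torus
$$\cA=\C\langle z_1^{\pm1},\dots,z_n^{\pm1},\sigma_1^{\pm1},\dots,\sigma_n^{\pm1}\rangle,\qquad \sigma_iz_i=qz_i\sigma_i,$$
in which all other pairs of generators commute. Since $q$ and $q^{-1}$ give isomorphic algebras, we assume $|q|>1$. With the symplectic form $\operatorname{Im}(k\Omega)$, the manifold $X$ is the product of a compact symplectic torus and a symplectic vector space $V=\R^{2n}$. The mirror of the first factor is the abelian variety
$$E=(\C^\times/q^{\Z})^n.$$
One therefore expects a holonomic module to be the same as a brane on $V$, asymptotic to a rational Lagrangian cone, with coefficients in coherent sheaves on $E$. A correspondence of this form, in any number of variables, was proposed by Kontsevich \cite{Kon} as part of his program with Soibelman.

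For $n=1$, the problem is the $q$-difference case of Birkhoff's generalized Riemann problem \cite{Bir}. Its solution rests on the work of Sauloy \cite{Sau}, van der Put--Reversat \cite{PR} and Ramis--Sauloy--Zhang \cite{RSZ}. Kontsevich and Soibelman expressed the answer as a sheaf on the elliptic curve with two anti-Harder--Narasimhan filtrations. For $n\geq2$, holonomic modules were studied by Sabbah \cite{Sab1}, but we know of no classification that allows irregular singularities.

Our answer is in terms of \emph{Stokes bundles} (Definition \ref{def:Stokes}). A Stokes bundle is a vector bundle $\cF$ on $E$ with a filtration $\cF^x_{\leq t}$ for each $x\in\R^n$. The jumps are given by rational quadratic forms in $x$, and the graded piece belonging to a quadratic form is semi-homogeneous, with slope prescribed by that form. The graphs of the differentials of these forms trace out a Lagrangian cone in $V$, the \emph{support}. Write $\Hol_\Lambda(\cA)$ for the category of finitely generated modules whose characteristic cone (Definition \ref{def:cone}) lies in $\Lambda\subset V$.

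\begin{theorem}[=Theorem \ref{thm:main}]
The characteristic cone of every holonomic $\cA$-module lies in a finite union of rational Lagrangian subspaces of $V$. Let $\Lambda$ be any cone in such a union. After a change of polarization by an element of $\mathrm{Sp}(2n,\Z)$, taking holomorphic solutions and filtering them by growth is an equivalence
$$\Hol_\Lambda(\cA)\overset{\simeq}{\longrightarrow}\{\text{Stokes bundles on $E$ with support in }\Lambda\}.$$
\end{theorem}

The right-hand side involves $q$ only through the elliptic curve. This has a purely algebraic consequence.

\begin{corollary}\label{cor:modular}
Up to equivalence, $\Hol_\Lambda(\cA)$ depends only on $\Lambda$ and on the isomorphism class of $\C^\times/q^{\Z}$.
\end{corollary}

For example, the levels $k$ and $k+1$ give equivalent categories. This is what the A-model predicts, because the two levels differ by an integral B-field.

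We work with abelian categories, and Stokes bundles serve as our model for the branes (Remark \ref{rem:branes}). We do not compare them with a Fukaya category defined by holomorphic curves, and we make no claim for $|q|=1$.

\subsection{Key ideas and organization of the article}

Section \ref{sec:modules} shows that, in a generic polarization, a holonomic module is an integrable $q$-difference system with Laurent polynomial coefficients. Its solutions then form a vector bundle on $E$.

Section \ref{sec:Stokes} introduces Stokes bundles. Each one defines a norm on the pullback of $\cF$ to $(\C^\times)^n$. The correspondence is characterized by requiring this norm to agree with the algebraic norm up to polynomial factors. Full faithfulness then follows from Liouville's theorem.

Section \ref{sec:forward} attaches a Stokes bundle to a module. In each direction at infinity, rational or not, we decompose the module formally into pieces that come from fewer variables. The decomposition diverges in general, but we show that it is $q$-Gevrey. Its truncations therefore solve the equations with an error of Gaussian size. An error this small can be corrected along a single ray, and the correction remains valid on an open cone.

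Section \ref{sec:theorem} constructs the inverse and proves the main theorem. In each direction, a Stokes bundle is an extension of Stokes bundles that come from fewer variables. This yields frames of moderate growth, which extend the bundle to a toric compactification.

Appendix \ref{app:surfaces} allows singular SYZ fibers and classifies holonomic modules over the quantized surfaces $uu'=f(w)$. The rest of the article does not depend on it.

\section{Holonomic modules over the quantum torus}\label{sec:modules}

This section fixes notation and reduces holonomic modules to integrable systems.

Fix a logarithm of $q$. Let $T=(\C^\times)^n$ and $R=\C[z_1^{\pm1},\dots,z_n^{\pm1}]$, and let $m\in\Z^n$ act by $(\sigma^mf)(z)=f(q^mz)$. Then $\cA=R\rtimes\Z^n$ is a noetherian ring. Equip $V=\R^n\times\R^n$ with the lattice $\Gamma=\Z^n\times\Z^n$ and the pairing
$$\{(x,\xi),(x',\xi')\}=\langle\xi',x\rangle-\langle\xi,x'\rangle .$$
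For $\gamma=(m,l)\in\Gamma$ put $Z^\gamma=q^{\langle l,m\rangle/2}z^l\sigma^m$. Then $Z^\gamma Z^\delta=q^{\{\gamma,\delta\}/2}Z^{\gamma+\delta}$, so $\mathrm{Sp}(\Gamma)$ acts on $\cA$. We call this action a \emph{change of polarization}. A left module with generators $e_1,\dots,e_r$ is \emph{holonomic} if the span of the $Z^\gamma e_j$ with $|\gamma|\leq\rho$ has dimension $O(\rho^n)$.

\subsection{The characteristic cone}

Each $v\in V$ grades $\cA$ by $\deg_vZ^\gamma=\{v,\gamma\}$. The degree of a sum, vector or matrix is the largest degree of a monomial in it, and $\ini_v$ denotes the part of largest degree. Let $\hat\cA_v$ be the ring of series in the $Z^\gamma$ with finitely many terms above any given degree.

\begin{definition}\label{def:cone}
The \emph{characteristic cone} of a finitely generated module $N$ is
$$\Lambda(N)=\{v\in V:\hat\cA_v\otimes_\cA N\neq0\}.$$
\end{definition}

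This is the invariant of Bieri--Strebel \cite{BS} and Brookes--Groves \cite{BrG}. The two lemmas below are variants of standard facts from these works and from tropical geometry \cite{MS}.

Write $N=\cA^r/I$, let $\be$ be the column of generators, and put $\gr_vN=\cA^r/\ini_vI$. Then
\begin{equation}\label{eq:criterion}
v\notin\Lambda(N)\iff \be=B\be\text{ for a matrix $B$ over $\cA$ with }\deg_vB<0\iff\gr_vN=0 .
\end{equation}
Indeed, the last two conditions both say that each basis vector of $\cA^r$ is the initial form of an element of $I$. This follows from $\hat\cA_vI=\hat\cA_v^r$ by truncating coefficients. Conversely, $1-B$ is invertible over $\hat\cA_v$.

\begin{lemma}\label{lem:tangent}
If $w\in\Lambda(\gr_vN)$, then $v+\epsilon w\in\Lambda(N)$ for all small $\epsilon>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:criterion}, it suffices to show that $\ini_w\ini_vI=\ini_{v+\epsilon w}I$. Let $P$ be the noetherian ring generated by the $z_i$, the $\sigma_i$ and a central variable $h$, graded by total degree, with $\deg_vh=0$. For a graded submodule $J\subset P^r$, let $J^\cA\subset\cA^r$ be the submodule generated by $J|_{h=1}$. Clearing denominators and homogenizing shows that $I=J^\cA$ for some $J$, and that $J\mapsto J^\cA$ commutes with taking initial submodules.

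The module $\ini_w\ini_vJ$ is generated by finitely many elements $\ini_w\ini_vg$ with $g\in J$ homogeneous. For small $\epsilon$ these equal $\ini_{v+\epsilon w}g$, so $\ini_w\ini_vJ\subset\ini_{v+\epsilon w}J$. Both sides have the Hilbert function of $J$, so they coincide.
\end{proof}

For a rational $n\times n$ matrix $S$, let $L_S=\{(x,Sx)\}\subset V$.

\begin{definition}
A \emph{system} is an $\cA$-module that is free of finite rank over $R$. A finitely generated module $N$ is \emph{transversal} if $\Lambda(N)$ lies in a finite union of subspaces $L_S$.
\end{definition}

Every system is holonomic, because the matrix of $\sigma^m$ involves only exponents of size $O(|m|)$. We will often use two facts. First, $R$ has no $\Z^n$-invariant ideals other than $0$ and $R$, since distinct monomials have distinct eigenvalues. Second, finitely generated projective modules over a complex Laurent polynomial ring are free \cite{Swan}.

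\begin{lemma}\label{lem:transversal}
\textup{(a)} The characteristic cone of a holonomic module lies in a finite union of rational subspaces of dimension $n$. Any such union is carried into a finite union of graphs $L_S$ by some element of $\mathrm{Sp}(\Gamma)$.

\textup{(b)} Every transversal module is a system.
\end{lemma}

\begin{proof}
(a) Let $W\subset V$ be a rational subspace with $\dim W>n$. Choose a sublattice $\Gamma'$ of rank $n+1$ on which $\gamma\mapsto\{\cdot,\gamma\}|_W$ is injective. By counting dimensions, each $e_j$ is killed by a nonzero combination of the $Z^\gamma$, $\gamma\in\Gamma'$. For $v\in W$ outside finitely many rational hyperplanes, each of these operators has a single leading monomial, so $v\notin\Lambda(N)$. Descending induction on $\dim W$ gives the first claim.

By linear algebra, every $n$-dimensional subspace has a Lagrangian complement. Rational points are Zariski dense in the Lagrangian Grassmannian, which is irreducible. Hence one rational Lagrangian is complementary to all the given subspaces, and $\mathrm{Sp}(\Gamma)$ moves it to $\{x=0\}$.

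(b) Apply \eqref{eq:criterion} to the points $(0,\xi)$ with $|\xi|=1$. By compactness, there are $\epsilon>0$ and finitely many relations $\be=B\be$ such that, for each $\xi$, all monomials $z^l\sigma^{m'}$ of one of the matrices $B$ satisfy $\langle\xi,m'\rangle\geq\epsilon$. For large $m$, take $\xi=-m/|m|$. Then $|m+m'|<|m|$, and $\sigma^m\be=\sigma^mB\be$ is an $R$-linear combination of the $\sigma^{m+m'}\be$. Thus $N$ is finitely generated over $R$. Its Fitting ideals are invariant, so it is projective, and hence free.
\end{proof}

\subsection{The mirror bundle}

Let $\pi:T\to E=T/q^{\Z^n}$ be the projection. We use the SYZ base coordinates
$$x=x(z)=(\log_{|q|}|z_1|,\dots,\log_{|q|}|z_n|),$$
so that $|z^l|=|q|^{\langle l,x\rangle}$ and $x(q^mz)=x(z)+m$. A function on a subset of $T$ is \emph{moderate} if it is bounded by $e^{C(1+|x|)}$. Two norms on a bundle are \emph{moderately equivalent} if their ratio and its inverse are moderate. Throughout, $C$ and $c$ denote positive constants that may change from line to line.

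A system $N$ is an equivariant vector bundle on $T$. It descends to a holomorphic vector bundle $\cF(N)$ on $E$, whose sections are the invariant holomorphic sections of $N$. A basis of $N$ defines a norm $|\cdot|_N$ on $\pi^*\cF(N)$, unique up to moderate equivalence.

For a symmetric matrix $S$, put $Q_S(x)=\frac12\langle Sx,x\rangle$. If $S$ is integral, let $N_S=Re$ with $\sigma^me=q^{-Q_S(m)}z^{-Sm}e$. Then $\Lambda(N_S)=L_S$. The line bundle $\cL_S=\cF(N_S)$ has the usual theta multipliers, and its local sections grow like $|q|^{Q_S(x)}$.

\section{Stokes bundles on the mirror torus}\label{sec:Stokes}

Subsection \ref{ss:def} defines the objects on the mirror side, and Subsection \ref{ss:realize} explains what it means for a system to correspond to one of them. Subsection \ref{ss:reduce} provides the tools for induction on $n$.

\subsection{The definition}\label{ss:def}

A bundle on an abelian variety is \emph{homogeneous} if it is an iterated extension of line bundles in $\mathrm{Pic}^0$. Homogeneous bundles form an abelian subcategory of the coherent sheaves, and a bundle is homogeneous if and only if its pullback under an isogeny is \cite{Muk}.

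Let $S$ be rational and symmetric. A bundle on $E$ has \emph{type $S$} if its pullback to $T/q^{d\Z^n}$ is the product of $\cL_{dS}$ and a homogeneous bundle for one, and hence every, $d\geq1$ with $dS$ integral. These are Mukai's semi-homogeneous bundles of slope $S$.

Consider a holomorphic vector bundle $\cF$ on $E$ with, for each $x\in\R^n$, a finite increasing filtration $\cF^x_{\leq t}$, $t\in\R$, by subbundles, running from $0$ to $\cF$. For a nonzero vector $f$ in a fiber, put $\nu_x(f)=\min\{t:f\in\cF^x_{\leq t}\}$. Write $\gr^x_t\cF=\cF^x_{\leq t}/\cF^x_{<t}$. The \emph{flag} at $x$ is the filtration without its labels $t$.

\begin{definition}\label{def:Stokes}
These data form a \emph{Stokes bundle} if there is a finite set $\cS$ of rational symmetric matrices with the following properties.
\begin{itemize}
\item[(S1)] For each $f$, the function $x\mapsto\nu_x(f)$ is continuous, and $\nu_x(f)\in\{Q_S(x):S\in\cS\}$.
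\item[(S2)] For each $x$ and $t$ there is a decomposition $\gr^x_t\cF=\bigoplus_{\langle\xi,x\rangle=2t}\cG_{x,\xi}$, compatible with the filtrations induced from all $y$ near $x$. On $\cG_{x,\xi}$, the values of $\nu_y$ are among the $Q_S(y)$ with $S\in\cS$ and $Sx=\xi$.
\item[(S3)] If $x$ is \emph{generic}, meaning that the numbers $Q_S(x)$ are distinct, then $\gr^x_{Q_S(x)}\cF$ has type $S$.
\end{itemize}
Morphisms are bundle maps that preserve all the filtrations. The \emph{support} is $\{(x,\xi):\cG_{x,\xi}\neq0\}$. The \emph{slopes} are the matrices $S$ for which a nonzero graded piece occurs in (S3).
\end{definition}

We record some consequences. By continuity, $\cS$ may be taken to be the set of slopes. Condition (S1) implies
\begin{equation}\label{eq:Lip}
|\nu_x(f)-\nu_y(f)|\leq C(|x|+|y|)\,|x-y|.
\end{equation}
Hence the flag at $y$ refines the flag at $x$ when $y$ is near $x$. The flag is constant on any connected set on which the signs of all $Q_S-Q_{S'}$ are constant. So only finitely many flags occur, and $\nu_{sx}=s^2\nu_x$ for $s>0$.

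The decomposition in (S2) is unique, and it is preserved by every endomorphism of $\gr^x_t\cF$ that preserves the nearby filtrations. To see this, choose $y$ such that the numbers $\langle\xi,y\rangle$ are distinct. The filtrations at $x+\epsilon y$ and $x-\epsilon y$ order the summands in opposite ways, so each summand is the intersection of one step from each.

For $n=1$, a Stokes bundle is a bundle with two flags, at $x=\pm1$, whose graded pieces are semistable of increasing slopes. These are the anti-Harder--Narasimhan filtrations mentioned in the introduction.

\begin{remark}\label{rem:branes}
The bundles $\cF^x_{<t}$ are the stalks of a constructible sheaf on $\R^n\times\R$ with coefficients in coherent sheaves on $E$. It jumps along the front of the Legendrian lift of the support. As with Stokes filtrations of differential equations \cite{Sab2,STWZ}, condition (S2) is the crossing condition for a sheaf with microsupport in this Legendrian. In this sense a Stokes bundle is a brane on $V$. Condition (S3) asks that its coefficient along $L_S$ be mirror to a brane on the subtori parallel to $L_S$. This interpretation is not used in the proofs.
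\end{remark}

\subsection{Realization by a system}\label{ss:realize}

Fix a Hermitian metric $|\cdot|$ on a Stokes bundle $\cF$ and put
$$\|f\|_x=\inf\Big\{\sum_j|q|^{\nu_x(f_j)}|f_j|:f=\sum_jf_j\Big\}.$$
Choose a smooth splitting of each of the finitely many flags. If $f=\sum_tf_t$ is the resulting decomposition at $x$, then
\begin{equation}\label{eq:split}
c\sum_t|q|^t|f_t|\leq\|f\|_x\leq\sum_t|q|^t|f_t|,
\end{equation}
with $c$ independent of $x$. Morphisms are bounded for $\|\cdot\|_x$, uniformly in $x$. By \eqref{eq:Lip}, the ratio $\|\cdot\|_x/\|\cdot\|_y$ is moderate when $|x-y|$ is bounded. The \emph{Stokes norm} on $\pi^*\cF$ is the norm given at $z$ by $\|\cdot\|_{x(z)}$.

\begin{definition}
A system $N$ \emph{realizes} a Stokes bundle $\cF$ if $\cF(N)=\cF$ and $|\cdot|_N$ is moderately equivalent to the Stokes norm.
\end{definition}

\begin{lemma}\label{lem:faithful}
Suppose that $N$ realizes $\cF$.

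\textup{(a)} Let $f\neq0$ lie in the fiber over $e\in E$, and choose $z_s\in\pi^{-1}(e)$ with $x(z_s)=sx+O(1)$. Then
\begin{equation}\label{eq:growth}
\nu_x(f)=\lim_{s\to\infty}s^{-2}\log_{|q|}|f|_{N,z_s}.
\end{equation}

\textup{(b)} $N$ is the module of holomorphic sections of $\pi^*\cF$ with moderate Stokes norm.

\textup{(c)} If $N'$ realizes $\cF'$, then $\Hom_\cA(N,N')$ is the space of morphisms of Stokes bundles $\cF\to\cF'$.
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:split}, since the flag is constant along a ray. Part (b) holds because a moderate holomorphic function on $T$ is a Laurent polynomial. For (c), a module map has a moderate matrix, so it preserves the filtrations by (a). Conversely, a morphism of Stokes bundles is bounded for the Stokes norms, so it maps $N$ to $N'$ by (b).
\end{proof}

\subsection{Reduction of the dimension}\label{ss:reduce}

We use three \emph{elementary operations} on systems and on Stokes bundles.
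\begin{itemize}
\item[(E1)] Change the coordinates on $T$ by an element of $\mathrm{GL}(n,\Z)$.
\item[(E2)] For $S$ integral and symmetric, tensor with $N_S$; respectively, tensor with $\cL_S$ and add $Q_S$ to $\nu$. This moves characteristic cones and supports by $\xi\mapsto\xi+Sx$.
\item[(E3)] Replace $q$ by $q^d$. That is, restrict to $R\rtimes d\Z^n$; respectively, pull back to $T/q^{d\Z^n}$ and multiply $\nu$ by $d$. This moves characteristic cones and supports by $\xi\mapsto d\xi$.
\end{itemize}
The first two are induced by elements of $\mathrm{Sp}(\Gamma)$. The assertion about cones in (E3) holds because a finite monomial basis of $\cA$ over the subalgebra remains a basis after completion. All three operations preserve transversality in both directions.

\begin{lemma}\label{lem:elementary}
A system realizes some Stokes bundle if and only if its transform by an elementary operation does. A Stokes bundle is realized by a transversal module if and only if its transform is.
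\end{lemma}

\begin{proof}
Only the descent along (E3) needs an argument. If the restriction of $N$ realizes a Stokes bundle, its filtrations descend to $E$ by \eqref{eq:growth}, and the decompositions in (S2) descend by uniqueness. If the pullback of $\cF$ is realized by $N$, then $N$ is stable under all $\sigma^m$ by Lemma \ref{lem:faithful}(b) and \eqref{eq:Lip}.
\end{proof}

Put $m_\circ=(1,0,\dots,0)$, and let primes refer to the last $n-1$ variables. For a system $N'$ with an automorphism $\phi$, the \emph{suspension} $\Sigma(N',\phi)$ is $\C[z_1^{\pm1}]\otimes N'$, with $\sigma_1$ acting as $\sigma_1\otimes\phi$. The characteristic polynomial of $\phi$ has invariant coefficients, so these are constant.

Similarly, for a bundle $\cF'$ on $E'$ with an automorphism $\phi$, let $\Sigma(\cF',\phi)$ be the bundle on $E$ whose sections satisfy $\phi\,s(qz_1)=s(z_1)$. If $\phi$ is an automorphism of a Stokes bundle, we suspend the filtration at $x'$ to obtain a filtration at $(x_1,x')$. The result is a Stokes bundle whose slopes kill $m_\circ$. Here (S3) holds because a homogeneous bundle with an automorphism has an invariant flag with quotients in $\mathrm{Pic}^0$.

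\begin{lemma}\label{lem:suspension}
\textup{(a)} $N'$ is transversal if and only if $\Sigma(N',\phi)$ is.

\textup{(b)} If $N'$ realizes $\cF'$, then $\Sigma(N',\phi)$ realizes $\Sigma(\cF',\phi)$.

\textup{(c)} A system on which $\sigma_1$ acts locally finitely is a suspension.

\textup{(d)} A Stokes bundle whose slopes are integral and kill $m_\circ$ is a suspension.
\end{lemma}

\begin{proof}
(a) We show that $\Lambda(\Sigma(N',\phi))=\{\xi_1=0,\ (x',\xi')\in\Lambda(N')\}$. Choose generators $\be$ of $N'$ that span a $\phi$-stable vector space. They are killed by a nonzero polynomial in $\sigma_1$, which has a single leading monomial if $\xi_1\neq0$. Now let $\xi_1=0$. A relation as in \eqref{eq:criterion} for $N'$ is also one for the suspension. Conversely, given one for the suspension, discard the terms involving $z_1$ and replace $\sigma_1$ by the constant matrix of $\phi$.

(b) The norms are moderately equivalent for $0\leq x_1\leq1$. Moving to $j\leq x_1\leq j+1$ changes the comparison by $\phi^{\pm j}$. By Cayley--Hamilton, this is a combination of finitely many fixed powers of $\phi$ with coefficients at most $e^{C|j|}$.

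(c) Take for $N'$ the sum of the generalized eigenspaces of $\sigma_1$ with eigenvalues in $\{1\leq|a|<|q|\}$. Then $N=\bigoplus_jz_1^jN'$, and $N'\cong N/(z_1-1)N$ is free of finite rank over $R'$.

(d) This is a relative form of the classification of Fuchsian equations (cf.\ \cite{BG}). Consider pairs $(\cF',\phi)$ whose eigenvalues lie in $\{1\leq|a|<|q|\}$. Given two of them, let $\cH$ be the bundle of homomorphisms and $\psi$ its induced automorphism. The groups $\Hom$ and $\mathrm{Ext}^1$ of pairs fit into the long exact sequence of the maps $\psi-1$ on $H^i(E',\cH)$. The corresponding groups for the suspensions fit into that of $\sigma_1\otimes\psi-1$ on $\cO(\C^\times)\otimes H^i(E',\cH)$. For $j\neq0$, the map $q^j\psi-1$ is invertible, with inverse bounded in $j$. By the five lemma, $\Sigma$ is fully faithful on these pairs and bijective on $\mathrm{Ext}^1$. Its essential image is therefore closed under extensions.

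This image contains $\cL_S\otimes\mathcal P$ whenever $Sm_\circ=0$ and $\mathcal P\in\mathrm{Pic}^0(E)$. Each flag of $\cF$ is refined by a generic one, so by (S3) the image contains all subquotients of the flags. By full faithfulness, the inclusions between them and the projections in (S2) are also suspensions. The filtration at $x$ does not depend on $x_1$, since no $Q_S$ does. Restricting to $z_1=1$ gives the required Stokes bundle $\cF'$.
\end{proof}

\section{The mirror B-brane of a holonomic module}\label{sec:forward}

The goal of this section is to show that every transversal module $N$ realizes a Stokes bundle. We work near a unit vector $x_0\in\R^n$. Subsection \ref{ss:formal} constructs a formal model of $N$, Subsection \ref{ss:Gevrey} bounds the divergence of the formal isomorphism, and Subsection \ref{ss:lift} lifts it to an open cone.

\subsection{The formal model}\label{ss:formal}

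Let $\hat R$ be the ring of series in the $z^l$ with finitely many terms above any given degree, where $\deg z^l=\langle l,x_0\rangle$. For $v\in V$, let $\Gamma_v$ be the set of lattice points in the smallest rational subspace containing $v$. By a \emph{weight vector} for $\Gamma_v$ we mean a simultaneous generalized eigenvector of the $Z^\gamma$, $\gamma\in\Gamma_v$.

\begin{proposition}\label{prop:formal}
There is a $\Z^n$-equivariant isomorphism of $\hat R$-modules
$$\hat g:\hat R\otimes_RN^0\to\hat R\otimes_RN,\qquad N^0=\bigoplus_\xi N_\xi,$$
where $\xi$ runs over the finitely many vectors with $v=(x_0,\xi)\in\Lambda(N)$, and each $N_\xi$ has these properties:
\begin{itemize}
\item[(i)] $N_\xi$ is nonzero and transversal;
\item[(ii)] the $Z^\gamma$, $\gamma\in\Gamma_v$, commute, and $N_\xi$ has an $R$-basis of weight vectors for $\Gamma_v$;
\item[(iii)] the matrix of $\sigma^m$ on $N_\xi$ has degree at most $-\langle\xi,m\rangle+C$ for all $m$.
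\end{itemize}
\end{proposition}

\begin{proof}
In Steps 1--4 we fix $v=(x_0,\xi)\in\Lambda(N)$, write $\deg$ for $\deg_v$, and put $G=\gr_vN$ and $\hat N_v=\hat\cA_v\otimes_\cA N$.

\emph{Step 1: the initial module.} By Lemmas \ref{lem:tangent} and \ref{lem:transversal}, $G$ is a nonzero transversal system. It is graded by the group $\{v,\Gamma\}$. Let $\gamma\in\Gamma_v$. If $\delta\in\Gamma$ and $\{v,\delta\}=0$, then $\{\gamma,\delta\}=0$. So we may let $\theta_\gamma$ act on the component of degree $\{v,\delta\}$ by the scalar $q^{\{\gamma,\delta\}}$. Then $\phi_\gamma=\theta_\gamma^{-1}Z^\gamma$ is an $\cA$-linear automorphism of $G$, homogeneous of degree $\{v,\gamma\}$. Its characteristic polynomial has constant coefficients, which forces this degree to be zero. Hence $\Gamma_v$ is isotropic, and the $Z^\gamma$ commute.

Decompose $G$ into generalized eigenspaces of the $\phi_\gamma$. In each of these finitely many graded submodules, a homogeneous component consists of weight vectors of a single weight, and different degrees give different weights. In particular, each weight of $G$ occurs in only finitely many degrees. Each such component is a finitely generated projective module over the degree zero part of $R$, which is a Laurent polynomial ring. It follows that $G$ has an $R$-basis of homogeneous weight vectors $b_j$, of weights $\chi_j$. Represent them by homogeneous elements of $\cA^r$.

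\emph{Step 2: division.} Choose finitely many $g_i\in I$ whose initial forms generate $\ini_vI$. Choose $\epsilon>0$ with $\deg(g_i-\ini_vg_i)\leq\deg g_i-\epsilon$. A homogeneous element of $\cA^r$ is a homogeneous combination $\sum a_i\ini_vg_i+\sum r_jb_j$ with $r_j\in R$. Replacing $\ini_vg_i$ by $g_i$ leaves an error whose degree is lower by at least $\epsilon$. Iterating gives
$$\hat\cA_v^r=\hat\cA_vI\oplus\bigoplus_j\hat Rb_j .$$
The sum is direct because initial forms of elements of $\hat\cA_vI$ lie in $\ini_vI$. Thus $\hat N_v=\bigoplus\hat Rb_j=\hat R\otimes G$ as an $\hat R$-module. Under this identification, $Z^\delta$ acts as it does on $G$, plus an operator of degree at most $\deg Z^\delta-\epsilon$.

\emph{Step 3: lifting the weight vectors.} There are countably many weights in $G$, so some linear combination $D$ of the $Z^\gamma$, $\gamma\in\Gamma_v$, separates them. Fix a weight $\chi$, and let $a_1<\dots<a_s$ be the degrees in which it occurs. Filter $\hat N_v$ by degree, keeping only the steps
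$$F_{<a_1}\subset F_{\leq a_1}\subset F_{<a_2}\subset\dots\subset F_{\leq a_s}\subset\hat N_v .$$
On $F_{\leq a_i}/F_{<a_i}$, the operator $D-\chi(D)$ is the direct sum of a nilpotent and a bijective operator. On the other subquotients it is bijective, by Step 2 and a geometric series. Fitting decompositions pass to extensions, so $D-\chi(D)$ has one on $\hat N_v$. The projection $p_\chi$ onto the nilpotent part preserves the filtration by degree and kills $F_{<a_1}$. It induces on $G$ the projection onto the weight $\chi$, and its image is the space of weight vectors of weight $\chi$.

Replace $b_j$ by $p_{\chi_j}b_j$. This does not change its initial form, so we still have an $\hat R$-basis. Put $N_\xi=\bigoplus Rb_j$. Each $z^lb_j$ is a weight vector and each $p_\chi$ kills all terms of low degree. Hence $N_\xi$ is the sum of the images of the $p_\chi$. It is therefore an $\cA$-submodule, with $\hat R\otimes N_\xi=\hat N_v$, and it satisfies (ii) and (iii).

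\emph{Step 4: transversality.} Extend $\gamma\mapsto\log_{|q|}|\chi_j(\gamma)|$ linearly to the span of $\Gamma_v$, and let $d_j$ be its value at $v$. If $z^lb_i$ occurs in $\sigma^mb_j$, comparing weights and degrees gives
$$\deg z^l+d_i=\deg\sigma^m+d_j,\qquad\deg z^l+\deg b_i\leq\deg\sigma^m+\deg b_j .$$
Equality holds in the second relation exactly for the terms that survive in $G$. So the numbers $\deg b_j-d_j$ define a finite filtration of $N_\xi$ by $\cA$-submodules whose associated graded module is $G$. Hence $\Lambda(N_\xi)\subset\Lambda(G)$, which proves (i).

\emph{Step 5: the direct sum.} It remains to show that $\alpha:\hat R\otimes N\to\bigoplus_\xi\hat N_{(x_0,\xi)}$ is bijective. Each component is surjective by Step 2. Let $K$ be the completed fraction field of $\hat R$. The $\sigma_i$ are isometries of $K$.

We use the slope decomposition of difference modules \cite[\S14.4]{Ked}: over a complete non-archimedean field with an isometric automorphism, a finite-dimensional space with a bijective semilinear operator $\Phi$ is the direct sum, over $s\in\R$, of the subspaces on which $\deg\Phi^jf=sj+O(1)$ for $j\in\Z$. Applied to the commuting $\sigma_i$, it gives $K\otimes N=\bigoplus_\xi P_\xi$, with $\deg\sigma^mf=\deg f-\langle\xi,m\rangle+O(1)$ on $P_\xi$.

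The action of $\cA$ on $P_\xi$ extends to $\hat\cA_{(x_0,\xi)}$. So the projection to $P_\xi$ factors through $\hat N_{(x_0,\xi)}$, and $\alpha$ is injective. Conversely, $K\otimes\hat N_{(x_0,\xi)}$ is a quotient of $K\otimes N$, and by (iii) it is a quotient of $P_\xi$. Thus the source and target of $\alpha$ have the same rank. Its determinant generates a nonzero invariant ideal of $\hat R$. The initial ideal of this ideal is invariant, hence equals $R$. The ideal therefore contains an element with initial form $1$, which is a unit.
\end{proof}

\subsection{The $q$-Gevrey estimate}\label{ss:Gevrey}

In one variable, estimates of the following type are classical \cite{Bez,RSZ}.

\begin{lemma}\label{lem:Gevrey}
For $j\geq1$, every term $a_lz^l$ of degree $>-j$ in the matrices of $\hat g$ and $\hat g^{-1}$ satisfies $|l|\leq Cj$ and $|a_l|\leq e^{Cj^2}$.
\end{lemma}

\begin{proof}
Each of $\hat g^{\pm1}$ is an invariant vector $u$ of $\hat R\otimes H$, where $H$ is a system with $\hat R\otimes H\cong\hat R\otimes\End_R(N^0)$. Fix a basis of $H$. Call a continuous operator \emph{banded} if it has the form
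$$az^l\longmapsto\sum_{|l'|\leq C}B_{l,l'}\,a\,z^{l+l'},\qquad|B_{l,l'}|\leq e^{C(1+|l|)},$$
where $a$ is a constant vector. The banded operators form an algebra that contains the $\sigma^m$. Call an operator \emph{almost banded} if banded operators approximate it with errors of arbitrarily negative degree. These form an algebra that contains the matrices over $\hat R$, so the notion is preserved by formal isomorphisms. We claim that there is a finite sum
\begin{equation}\label{eq:parametrix}
\sum_ih_i(\sigma^{m_i}-1)=1-p,
\end{equation}
where the $h_i$ are almost banded and $p$ kills all vectors of sufficiently negative degree. It suffices to check this on each block of $\End_R(N^0)$.

On $\Hom_R(N_\xi,N_{\xi'})$ with $\xi\neq\xi'$, choose $m$ with $\langle\xi'-\xi,m\rangle>0$. By Proposition \ref{prop:formal}(iii), the series $\sum_{j\geq0}\sigma^{jm}$ converges and inverts $1-\sigma^m$.

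On $\End_R(N_\xi)$, let $\gamma_i=(m_i,l_i)$, $1\leq i\leq d$, be a basis of $\Gamma_v$. Then $\sigma^{m_i}$ acts as conjugation by $Z^{\gamma_i}$. By Proposition \ref{prop:formal}(ii), it has a Jordan decomposition $s_iu_i$. Here $s_i$ is diagonal in the basis of monomial multiples of matrix units, and $u_i$ is $R$-linear and unipotent. The joint eigenvalues of the $s_i$ lie in finitely many cosets of $q^{\Z^d}$. So the joint eigenvalues other than $(1,\dots,1)$ can be divided into $d$ classes, with $|s_i-1|\geq c$ on the $i$-th class. Let $h_i$ vanish outside this class, and on it let $h_i$ be the finite sum
$$(s_iu_i-1)^{-1}=\sum_{j\geq0}(-s_i)^j(s_i-1)^{-j-1}(u_i-1)^j .$$
This operator is banded. The joint eigenvalue $(1,\dots,1)$ occurs in only finitely many degrees, because $x_0$ lies in the span of the $m_i$. This proves \eqref{eq:parametrix}.

Choose banded approximations $h_i'$ such that $\Theta=1-\sum h_i'(\sigma^{m_i}-1)$ differs from $p$ by an operator of degree at most $-1$. Then $\Theta$ is banded and $\Theta u=u$. Write $u=u'+u''$, with $u'$ polynomial and $u''$ of very negative degree. We have $u=\Theta^ju'+\Theta^ju''$ and $\deg\Theta^ju''\leq-j$. The exponents of $\Theta^ju'$ are at most $Cj$, and its coefficients are at most $e^{Cj^2}$.
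\end{proof}

\subsection{The Stokes filtration}\label{ss:lift}

\begin{proposition}\label{prop:forward}
Every transversal module $N$ realizes a Stokes bundle, whose support is $\Lambda(N)$.
\end{proposition}

\begin{proof}
We use induction on $n$, for all $q$ at once. The case $n=0$ is trivial.

\emph{Step 1: the model.} Let $v=(x_0,\xi)\in\Lambda(N)$ and $0\neq\gamma=(m,l)\in\Gamma_v$. Since $v$ lies in a rational graph $L_S$, so does $\gamma$, and hence $m\neq0$. By (E1) and (E3) we can arrange $m=m_\circ$, and then by (E2) also $l=0$. Now $\sigma_1$ acts locally finitely on the transform of $N_\xi$. By Lemmas \ref{lem:elementary} and \ref{lem:suspension} and induction, $N_\xi$ realizes a Stokes bundle $\cF_\xi$, and each of its slopes $S$ satisfies $\gamma\in L_S$. By \eqref{eq:growth}, $\cF_\xi$ does not depend on $\gamma$. So every slope of $\cF_\xi$ satisfies $Sx_0=\xi$.

Put $\cF^0=\bigoplus\cF_\xi$ and $t_\xi=\frac12\langle\xi,x_0\rangle$. On $\cF_\xi$, the function $\nu_{x_0}$ is the constant $t_\xi$. Write $\cF=\cF(N)$.

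\emph{Step 2: truncation.} Let $\Delta\subset T$ be a small ball whose closure embeds in $E$. Let $m\in\Z^n$ be large, with $\big|m/|m|-x_0\big|\leq\delta$. Take $\delta$ small compared with the constant in Lemma \ref{lem:Gevrey}. Then for $j\geq1$, a monomial of degree at most $-j$ with $|l|\leq C(j+1)$ satisfies
\begin{equation}\label{eq:monomial}
|z^l|\leq|q|^{-j|m|/2}\quad\text{on }q^m\Delta .
\end{equation}
Let $g_m$ and $g_m'$ be the sums of the terms of $\hat g$ and $\hat g^{-1}$ of degree $>-\epsilon|m|$. For small $\epsilon$ and $j\leq2\epsilon|m|$, the decay in \eqref{eq:monomial} dominates $e^{Cj^2}$. Hence $g_m$ and $g_m'$ are bounded by $e^{C|m|}$ on $q^m\Delta$.

For $|m'-m|$ bounded, consider the polynomial matrices
$$\sigma_i(g_m)-g_m,\qquad g_{m'}-g_m,\qquad g_m'g_m-1,$$
where $\sigma_i$ acts on $\Hom_R(N^0,N)$. Each has degree at most $-\epsilon|m|+O(1)$, exponents at most $C\epsilon|m|$, and coefficients at most $e^{C\epsilon^2|m|^2}$. By \eqref{eq:monomial}, each is $O(e^{-c|m|^2})$ on $q^m\Delta$ if $\delta$ and $\epsilon$ are small enough.

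Identify $q^m\Delta$ with $\pi(\Delta)$. Write $|\cdot|_m$ for the supremum norms induced there by $|\cdot|_N$ and $|\cdot|_{N^0}$. We have obtained holomorphic isomorphisms $g_m:\cF^0\to\cF$ over $\pi(\Delta)$ with
\begin{equation}\label{eq:approx}
|g_m^{\pm1}|_m\leq e^{C|m|},\qquad|g_{m'}-g_m|_m\leq e^{-c|m|^2}\quad\text{for }|m'-m|\text{ bounded}.
\end{equation}
One lattice step in $m$ changes the norms by a factor of at most $e^{C|m|}$.

\emph{Step 3: correction along the ray.} We follow Levinson's method \cite{Lev}. Choose lattice points $m_j=jx_0+O(1)$, and write $g_{m_{j+1}}^{-1}g_{m_j}=1+\rho_j$. Then $|\rho_j|_{m_j}\leq e^{-cj^2}$. By Step 1 and \eqref{eq:Lip}, on the block $\Hom(\cF_\xi,\cF_{\xi'})$ we have
\begin{equation}\label{eq:block}
|\cdot|_{m_j}=|q|^{(t_{\xi'}-t_\xi)j^2+O(j)}\,|\cdot|
\end{equation}
for a fixed norm $|\cdot|$. Let $\Pi$ be the projection of $\End\cF^0$ onto the blocks with $t_{\xi'}<t_\xi$. For $j\geq j_0$, consider the equation
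$$\Phi_j=1+\sum_{j_0\leq i<j}\Pi(\rho_i\Phi_i)-\sum_{i\geq j}(1-\Pi)(\rho_i\Phi_i)$$
for holomorphic endomorphisms $\Phi_j$ of $\cF^0$ over $\pi(\Delta)$. Suppose that $\sup_i|\Phi_i|_{m_i}\leq1$. By \eqref{eq:block}, the two sums are bounded in the norm $|\cdot|_{m_j}$ by
$$\sum_{i<j}e^{-c(j^2-i^2)+Cj-ci^2}+\sum_{i\geq j}e^{Ci-ci^2}\leq e^{-c'j^2}.$$
So for large $j_0$ the equation has a solution by contraction, and $|\Phi_j-1|_{m_j}=O(e^{-c'j^2})$. The solution satisfies $\Phi_{j+1}=(1+\rho_j)\Phi_j$. Hence $g_\Delta=g_{m_j}\Phi_j$ is independent of $j$, and $|g_\Delta-g_{m_j}|_{m_j}\leq e^{-cj^2}$.

Now let $|m-m_j|\leq\delta'j$, and join $m_j$ to $m$ by a shortest lattice path. By \eqref{eq:approx},
$$|g_\Delta-g_m|_m\leq Cj\,e^{C\delta'j^2}e^{-cj^2}.$$
For small $\delta'$ this is at most $e^{-cj^2/2}$. Thus $g_\Delta$ is an isomorphism, and $|g_\Delta^{\pm1}|_m\leq e^{C|m|}$ for all large $m$ in an open cone around $x_0$.

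\emph{Step 4: gluing.} Cover $E$ by finitely many sets $\pi(\Delta)$. On an overlap, $g_\Delta$ and $g_{\Delta'}$ are both within $e^{-cj^2}$ of the same truncation of $\hat g$ along the ray. By \eqref{eq:block}, $g_{\Delta'}^{-1}g_\Delta-1$ lies in the image of $\Pi$. So the transition maps preserve the filtration of $\cF^0$ at $x_0$ and induce the identity on its graded pieces. They therefore also preserve the filtrations at all nearby $x$, which refine it.

Transporting by the $g_\Delta$ gives filtrations of $\cF$ for $x$ in an open cone around $x_0$. They satisfy (S1)--(S3) there, with $\cG_{x_0,\xi}=\cF_\xi$. By Step 3, the Stokes norm is moderately equivalent to $|\cdot|_N$ over this cone. The filtrations are then given by \eqref{eq:growth}, so those obtained from different $x_0$ agree. Finitely many such cones cover $\R^n\setminus0$, and at $x=0$ we put $\nu=0$. This gives a Stokes bundle realized by $N$. Its support is $\Lambda(N)$, because $\cF_\xi\neq0$ exactly when $(x_0,\xi)\in\Lambda(N)$.
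\end{proof}

\begin{remark}\label{rem:natural}
The submodule $N_\xi\subset\hat N_v$ is the span of the weight vectors, so it is functorial in $N$. The isomorphism $\cG_{x_0,\xi}\cong\cF(N_\xi)$ is natural. Indeed, a module map commutes with the $g_\Delta$ up to $O(e^{-cj^2})$ along the ray, and such an error induces zero on the graded pieces.
\end{remark}

\section{The mirror theorem}\label{sec:theorem}

We now reconstruct a module from its Stokes bundle. As in Deligne's treatment of regular connections \cite{Del}, the algebraic structure will come from moderate growth and GAGA. Call a frame of $\pi^*\cF$ \emph{moderate} if the norm it defines is moderately equivalent to the Stokes norm.

\begin{proposition}\label{prop:inverse}
Every Stokes bundle $\cF$ is realized by a transversal module.
\end{proposition}

\begin{proof}
We again use induction on $n$. Fix a unit vector $x_0$.

\emph{Step 1: the graded pieces.} Let $\cG=\cG_{x_0,\xi}$ and $\cS_\xi=\{S\in\cS:Sx_0=\xi\}$. For $y\in\R^n$ and a nonzero vector $f$ of $\cG$, put
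$$\nu'_y(f)=\epsilon^{-2}\Big(\nu_{x_0+\epsilon y}(f)-\tfrac12\langle\xi,x_0\rangle-\epsilon\langle\xi,y\rangle\Big),\qquad0<\epsilon\ll1 .$$
This is one of the numbers $Q_S(y)$ with $S\in\cS_\xi$, so by continuity it does not depend on $\epsilon$. It defines a Stokes structure on $\cG$. Conditions (S1) and (S3) are inherited from $\cF$. Condition (S2) at $y$ follows from (S2) for $\cF$ at $x_0+\epsilon y$, because that decomposition is preserved by the projection onto the summand coming from $\cG$.

The differences of elements of $\cS_\xi$ kill $x_0$. By continuity, $\nu'-Q_S$ is therefore invariant under translation along $x_0$ for $S\in\cS_\xi$. It follows that $\nu'_x=\nu_x$ on $\cG$ for $x$ near $x_0$.

These differences are rational matrices, so they also kill a common nonzero lattice vector. After elementary operations, the slopes of $(\cG,\nu')$ are integral and kill $m_\circ$. By Lemmas \ref{lem:faithful}--\ref{lem:suspension} and induction, $(\cG,\nu')$ is realized by a transversal module $N_\xi$.

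\emph{Step 2: frames on a cone.} Let $U$ be a thin open convex cone around $x_0$, and let $T_U=\{z:x(z)\in U\}$, a Stein manifold. Lift bases of the $N_\xi$ by a smooth splitting of the flag at $x_0$ over $E$. By \eqref{eq:split} and Step 1, this gives a smooth moderate frame of $\pi^*\cF$ on $T_U$. We make it holomorphic, one step of the flag at a time.

Suppose that $\pi^*\cF^{x_0}_{<t}$ has a holomorphic moderate frame $\mathbf b$, and let $s$ be a vector of the smooth frame at level $t$. Then $\bar\partial s=\mathbf b\beta$ for a column $\beta$ of $\bar\partial$-closed $(0,1)$-forms. The form $\bar\partial$ of the splitting is defined on $E$ and strictly lowers the filtration at $x_0$. It is thus bounded for the Stokes norm on $T_U$, and $\beta$ is moderate with respect to the flat metric on $T$.

The weight $\varphi=C\sqrt{1+|x|^2}$ has Levi form at least $c(1+|x|)^{-3}$. H\"ormander's theorem \cite{Hor,Dem} gives a solution of $\bar\partial u=\beta$ with
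$$\int_{T_U}|u|^2e^{-\varphi}\leq c^{-1}\int_{T_U}(1+|x|)^3|\beta|^2e^{-\varphi},$$
which is finite for large $C$. The section $s-\mathbf bu$ is holomorphic. Apply the mean value inequality to it on balls of fixed radius, in holomorphic frames of $\cF$ adapted to the flag at the center, and use \eqref{eq:Lip} and \eqref{eq:split}. This shows that $s-\mathbf bu$, and hence $u$, is moderate at distance at least $1$ from the boundary. Adjoining these sections to $\mathbf b$ gives a holomorphic moderate frame of $\pi^*\cF^{x_0}_{\leq t}$ over a smaller convex set.

After finitely many steps, we have a holomorphic moderate frame of $\pi^*\cF$ for large $x$ in a cone around $x_0$. It is adapted to the flag at $x_0$ and induces the chosen bases of the $N_\xi$.

\emph{Step 3: compactification.} Finitely many of these cones cover $\R^n\setminus0$. Choose a smooth projective toric compactification $\overline T$ with boundary $D=\bigcup D_\rho$. Take its fan so fine that the star of each ray $\rho$, minus the origin, lies in one of our cones. We use the convention that $x$ tends to infinity along $\rho$ near a general point of $D_\rho$. The corresponding frame $\mathbf b_\rho$ is then defined on the intersection of $T$ with a neighborhood of the whole of $D_\rho$. The transition matrices between these frames are moderate, hence meromorphic with poles on $D$.

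Let $\overline\cF$ be the sheaf on $\overline T$ of moderate holomorphic sections of $\pi^*\cF$ whose coordinates in $\mathbf b_\rho$ have no pole along $D_\rho$, for every $\rho$. Near a point of $D_\rho$, it is contained in $\mathbf b_\rho\,\cO(aD)^r$ for some $a$, where $r$ is the rank. There it is the kernel of the map to the polar parts along the components of $D$, which is a map of coherent sheaves. So $\overline\cF$ is coherent, and it is algebraic by GAGA \cite{Ser}.

Its algebraic sections over $T$ form a projective, hence free, $R$-module $N$. A basis of $N$ is related to each $\mathbf b_\rho$ by a matrix that is meromorphic, with meromorphic inverse and poles only on $D$. It is therefore a moderate frame on all of $T$. It follows that $N$ consists of all moderate holomorphic sections. By \eqref{eq:Lip} it is stable under the $\sigma^m$, so it is a system that realizes $\cF$.

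\emph{Step 4: transversality.} Suppose that a holomorphic function is moderate for large $x$ in an open cone around $x_0$. By Cauchy's estimates, the exponents of its Laurent series satisfy $\langle l,x_0\rangle\leq C-c|l|$, so the series lies in $\hat R$. The frame of Step 2 is thus a basis of $\hat R\otimes N$. In this basis the $\sigma^m$ are block triangular, and the diagonal blocks are those of the $N_\xi$. For $v=(x_0,\xi')$, the functor $\hat\cA_v\otimes-$ is right exact and factors through $\hat R\otimes-$. Hence $v\in\Lambda(N)$ implies $v\in\Lambda(N_\xi)$ for some $\xi$. By Proposition \ref{prop:forward}, $\Lambda(N_\xi)\subset\bigcup_{S\in\cS}L_S$.

Finally, let $v=(0,\xi')\neq0$ and let $\be$ be a basis of $N$. Choose $m$ with $\langle\xi',m\rangle>0$. Then $\be=B\sigma^m\be$ for a matrix $B$ over $R$, so $v\notin\Lambda(N)$. Thus $\Lambda(N)\subset\bigcup_{S\in\cS}L_S$.
\end{proof}

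\begin{theorem}\label{thm:main}
Let $|q|>1$ and $n\geq1$.
\begin{itemize}
\item[(a)] The functor $N\mapsto\cF(N)$, with the filtrations \eqref{eq:growth}, is an equivalence from transversal modules to Stokes bundles on $E$. The support of $\cF(N)$ is $\Lambda(N)$. The inverse takes holomorphic sections of $\pi^*\cF$ with moderate Stokes norm.
\item[(b)] The characteristic cone of every holonomic module lies in a finite union of rational Lagrangian subspaces. If $\Lambda$ is a cone in such a union, then after a change of polarization, $\Hol_\Lambda(\cA)$ is equivalent to the category of Stokes bundles with support in $\Lambda$.
\end{itemize}
\end{theorem}

\begin{proof}
The functor in (a) is defined by Proposition \ref{prop:forward}. It is fully faithful by Lemma \ref{lem:faithful}, which also describes the inverse, and essentially surjective by Proposition \ref{prop:inverse}.

By Lemma \ref{lem:transversal}, a holonomic module is transversal in some polarization. Its characteristic cone then lies in the union of the $L_S$ over its slopes. The slopes are symmetric, so these subspaces are Lagrangian. Given $\Lambda$, Lemma \ref{lem:transversal}(a) provides a polarization in which every object of $\Hol_\Lambda(\cA)$ is transversal, and (a) applies.
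\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:modular}]
The polarization can be chosen in terms of $\Lambda$ alone. The parameter $q$ enters Definition \ref{def:Stokes} only through $E$ and the N\'eron--Severi classes of the $\cL_S$. Every integral symmetric matrix is an integral combination of matrices $aa^{t}$ with $a\in\Z^n$. The class attached to $aa^t$ is the pullback of the class of a point under the homomorphism $a:E\to\C^\times/q^{\Z}$. These classes are therefore determined by the elliptic curve.
\end{proof}

\appendix
\section{Surfaces with singular SYZ fibers}\label{app:surfaces}

In this appendix, we return to the surfaces $uu'=f(w)$, $w\neq0$, studied in \cite{SY1}. We show that each nodal fiber adds one piece of linear algebra to the Stokes bundle. The argument adapts the gluing of $\mathcal D$-modules by nearby and vanishing cycles \cite{Kas}.

Let $n=1$. Let $f$ be a polynomial with simple nonzero roots $a_0,\dots,a_\ell$ that are distinct modulo $q^{\Z}$. The quantized surface is the noetherian subalgebra $\cA_f\subset\cA$ generated by $\sigma^{\pm1}$, $u=z^{-1}$ and $u'=zf(\sigma)$. It satisfies
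$$uu'=f(\sigma),\qquad u'u=f(q^{-1}\sigma),\qquad\cA_f[u^{-1}]=\cA .$$
A finitely generated $\cA_f$-module $M$ is \emph{holonomic} if each of its elements has a nonzero annihilator. Replacing $z$ by $z\sigma^j$ leaves $\cA_f$ unchanged, and it makes $N=M[u^{-1}]$ transversal for all but finitely many $j$.

Let $v=(1,0)$. For a Stokes bundle $\cF$, the bundle $\cG_{1,0}$ is homogeneous. For $a\in\C^\times$, consider its summand that is an iterated extension of copies of $\Sigma(\C,a)$. By the proof of Lemma \ref{lem:suspension}(d), this summand is functorially of the form $\Sigma(\Psi_a,\sigma)$, where $\sigma$ has the single eigenvalue $a$ on $\Psi_a$. If $\cF=\cF(N)$, then $\Psi_a$ is the generalized $a$-eigenspace of $\sigma$ on $\hat N_v$, by Remark \ref{rem:natural}.

\begin{theorem}
Holonomic $\cA_f$-modules $M$ with $M[u^{-1}]$ transversal form a category equivalent to that of the following data: a Stokes bundle on $\C^\times/q^{\Z}$ and, for each root $a_i$, a finite-dimensional space $\Phi_i$ with maps
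$$\Psi_{a_i}\xrightarrow{\ \alpha_i\ }\Phi_i\xrightarrow{\ \beta_i\ }\Psi_{a_i},\qquad\beta_i\alpha_i=f(\sigma).$$
\end{theorem}

\begin{proof}
Grade both algebras by $\deg_v$. Filter $M$ and $N$ by letting $F_j$ consist of the operators of degree at most $j$ applied to a fixed finite set of generators. The two algebras agree in degrees at most $0$, so $F_jM\to F_jN$ is surjective for $j\leq0$. The kernel of $M\to N$ is finitely generated and $u$-torsion. The Rees ring of $\cA_f$ is noetherian, so by the Artin--Rees lemma this kernel meets $F_jM$ trivially for $j\ll0$. Writing $\hat M=\varprojlim M/F_jM$, we obtain
\begin{equation}\label{eq:fiber}
M=N\times_{\hat N_v}\hat M .
\end{equation}

Take the initial form of an operator that kills a generator, and multiply it by a power of $u$ or $u'$. Doing this for each generator gives a nonzero polynomial $b$ such that $b(q^{-j}\sigma)$ kills $F_jM/F_{j-1}M$ for all $j$. These quotients are thus finite-dimensional, and each eigenvalue of $\sigma$ occurs in finitely many of them. Hence $\hat M$ is the completion of the submodule $\bigoplus_aM_a$ of generalized eigenvectors.

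The maps $u':M_a\to M_{qa}$ and $u:M_{qa}\to M_a$ are bijective unless $a$ is a root of $f$. So $M_a=\Psi_a$, except when $a=q^ja_i$ with $j\geq1$. Put $\Phi_i=M_{qa_i}$, $\alpha_i=u'$ and $\beta_i=u$. Since $a_i$ is a simple root, the action of $\sigma$ on $\Phi_i$ is the unique solution of $f(q^{-1}\sigma)=\alpha_i\beta_i$ with the single eigenvalue $qa_i$. Therefore the data determine $\hat M\to\hat N_v$ functorially, and arbitrary data define such a map. By \eqref{eq:fiber} and Theorem \ref{thm:main}, our functor is fully faithful.

Given arbitrary data, define $M$ by \eqref{eq:fiber}. For $j\ll0$ it contains $F_jN$, and $M/F_jN=\hat M/F_j\hat N_v$. It is thus finitely generated, with localization $N$ and completion $\hat M$. The kernel of $M\to N$ is $u$-torsion, so $M$ is holonomic.
\end{proof}

\end{document}
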